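\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newcommand{\D}{{\mathrm D}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\lr}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}

\newenvironment{prf}[1][Proof]{\medskip\noindent{\bf #1} }
{\hfill{\vrule height6pt width6pt depth0pt}\medskip\par}

\title{Scattering for the Dirac--Klein--Gordon System\\ in the Critical Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
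\maketitle

\begin{abstract}
We prove that small solutions of the massive Dirac--Klein--Gordon system in three space dimensions scatter when the data lie in the critical space $L^2\times H^{1/2}\times H^{-1/2}$. No angular regularity is assumed, and the two masses are arbitrary positive numbers. In particular, the resonant case $m\geq 2M$ is included.
\end{abstract}

\section{Introduction}

The Strichartz estimate $L^2_tL^\infty_x$ fails for waves in three space dimensions \cite{KM}, and similar logarithmic divergences appear in many nonlinear problems at the critical regularity. The usual remedy is to give the data a little more smoothness, in all variables or only in the angular ones. A well-known example is the Dirac--Klein--Gordon system on $\R^{1+3}$,
\begin{equation}\label{dkg}
i\partial_t\psi=H\psi-\phi\beta\psi,\qquad
(\partial_t^2-\Delta+m^2)\phi=\lr{\beta\psi,\psi}.
\end{equation}
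Here $\phi$ is real, $\psi$ takes values in $\C^4$, $H=-i\alpha\cdot\nabla+M\beta$, and $\alpha_1,\alpha_2,\alpha_3,\beta$ are anticommuting Hermitian matrices with square $1$. The critical space for $(\psi,\phi,\partial_t\phi)$ is $L^2\times H^{1/2}\times H^{-1/2}$. The purpose of this paper is to prove scattering in exactly this space.

We always assume $M,m>0$, and constants may depend on the masses. Write $\lr{\xi}_m=(m^2+|\xi|^2)^{1/2}$, $\D=-i\nabla$, $z=\lr{\D}_m^{1/2}\phi+i\lr{\D}_m^{-1/2}\partial_t\phi$ and $U=(z,\psi)$. The critical space becomes $\cH=L^2(\R^3;\C)\times L^2(\R^3;\C^4)$, which we give the real inner product $(U,U')=\mathrm{Re}\int(z\bar z'+2\lr{\psi,\psi'})$ and the corresponding norm $\|\cdot\|$. The system reads $\partial_tU+i\cL U=iB(U,U)$, where $\cL=\mathrm{diag}(\lr{\D}_m,H)$ and, with $\phi_j=\mathrm{Re}\,\lr{\D}_m^{-1/2}z_j$,
$$B(U_1,U_2)=\Big(\lr{\D}_m^{-1/2}\mathrm{Re}\lr{\beta\psi_1,\psi_2},\ \tfrac12(\phi_1\beta\psi_2+\phi_2\beta\psi_1)\Big).$$
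Note that $B$ is bounded from $\cH\times\cH$ to $H^{-2}$, and that $(B(U_1,U_2),U_3)$ is symmetric in its three arguments.

\begin{defi}
A solution $U$ scatters to $f_\pm\in\cH$ if $\e^{it\cL}U(t)\to f_\pm$ in $\cH$ as $t\to\pm\infty$.
\end{defi}

D'Ancona, Foschi and Selberg \cite{DFS} found the null structure of the Dirac equation in \eqref{dkg} and proved local well-posedness at every subcritical regularity. X.~Wang \cite{Wa} obtained scattering for $m<2M$ in a critical Besov space with one angular derivative. The best published results that we know are the following.

\begin{thm}{\rm (Bejenaru--Herr \cite{BH}, Candy--Herr \cite{CH})}\label{old}
The solution with data $U_0$ is global and scatters in each of these cases:\\
(I) $m<2M$, $s>0$ and $\|U_0\|_{H^s}$ is small;\\
(II) $\|(1-\Delta_{sph})^{s/2}U_0\|$ is small, where $s>0$ if $m\leq 2M$ and $s>7/30$ if $m>2M$.
\end{thm}

This leaves the following question. {\sf Does scattering hold with $s=0$, and if so, for which masses?} We show that it holds for all of them.

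\begin{thm}\label{main}
Let $M,m>0$. There is $\varepsilon>0$ such that every $U_0\in\cH$ with $\|U_0\|\leq\varepsilon$ gives a solution $U\in C(\R;\cH)$ which scatters in both time directions. This solution is a Lipschitz function of $U_0$, uniformly in time, and it is the usual $H^2$ solution if $U_0\in H^2$. The maps $U_0\mapsto f_\pm$ are bi-Lipschitz, and their ranges contain the ball of radius $\varepsilon/2$.
\end{thm}

The same estimates apply to some large solutions. For large data with additional regularity, compare \cite{CH2}.

\begin{thm}\label{large}
Let $M,m>0$.\\
(I) For every $f_+\in\cH$ there is a solution on some $[t_0,\infty)$ which scatters to $f_+$.\\
(II) For every $z_0\in L^2$ there is $\varepsilon>0$ such that the data $(z_0,\psi_0)$ with $\|\psi_0\|_{L^2}\leq\varepsilon$ give a global solution which scatters in both directions.
\end{thm}

\begin{rem}
The solution in Theorem \ref{main} is the unique limit of $H^2$ solutions, and it is unique in a ball of the space $S$ of Section 5. We do not claim uniqueness in all of $C(\R;\cH)$. For the Dirac--wave system, where the scattering is modified, see \cite{Bo}.
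\end{rem}

\begin{rem}
A similar sum over angular scales appears in the paper of Fang and Wang \cite{FW}. They disprove the endpoint Strichartz estimate by following a wave along a light ray. In the variables $k=|\xi|+\xi^\parallel$, $y=\xi^\perp/k$, every dyadic range of $|y|$, that is, every angular scale, contributes equally. They also prove scale-invariant $L^\infty_x$ estimates by taking a geometric mean of two bounds on opposite sides of the scaling. Our treatment of the angular scale resembles this second device. At each angle we prove two non-critical bounds, one of them in the variables $(k,y)$, and together they make the angles summable. Section 3 does the same for the scales near the resonant set.
\end{rem}

\begin{rem}
Several tools are borrowed. The Whitney decomposition is from \cite{TVV}, the decomposition by size from \cite{KT}, and the gain for small Fourier support is in the spirit of \cite{MVV}. For $V^2$ spaces see \cite{HHK}. The pairing in Lemma \ref{cell} is the doubling technique of Klainerman and Machedon (see \cite{FK}). A cancellation in the second iterate, as in Section 4, was used for the Maxwell--Klein--Gordon system in \cite{MS}. Lemma \ref{sew} is modelled on the sewing argument of \cite{Yo,Gu}.
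\end{rem}

\section{Non-resonant Case}

In this section and the next we estimate the interaction of two free waves. Put $b_t(f,g)=\e^{it\cL}B(\e^{-it\cL}f,\e^{-it\cL}g)$ and, for bounded intervals $I$,
$$T_I(u,v,w)=\int_I\big(b_t(u(t),v(t)),w(t)\big)\dd t,\qquad
\cD(u,v)(t)=i\int_0^tb_s(u(s),v(s))\dd s.$$
The form $T_I$ is symmetric. Let $P_\lambda$, $\lambda=1,2,4,\dots$, be the Littlewood--Paley projections, with symbols supported in $A_1=\{|\xi|\leq2\}$ and $A_\lambda=\{\lambda/2\leq|\xi|\leq2\lambda\}$. Let $\cH_\lambda\subset\cH$ consist of the functions with Fourier support in $A_\lambda$. For three frequencies $\lambda_1,\lambda_2,\lambda_3$ we set
$$\lambda=\max\lambda_j,\quad\mu=\min\lambda_j,\quad\lambda_*=\min(\lambda_1,\lambda_2),\quad R=\lambda/\mu,\quad L=\log^2(2R).$$
We may assume $\lambda_1\lambda_2\lambda_3\sim\mu\lambda^2$, as otherwise $T_I$ vanishes. Finally,
$$\|w\|_{V^p}=\sup_t\|w(t)\|+\sup_{t_0<t_1<\cdots}\Big(\sum_i\|w(t_{i+1})-w(t_i)\|^p\Big)^{1/p},$$
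and $I_1,I_2,\dots$ always denote disjoint bounded intervals.

\begin{prop}\label{two}
There is $c\in(0,1/2)$ with the following property. If $f\in\cH_{\lambda_1}$ and $g_i\in\cH_{\lambda_2}$ have norm at most $1$, and $w_i:\R\to\cH_{\lambda_3}$ satisfy $\|w_i\|_{V^2}\leq1$, then
\begin{equation}\label{div}
\sum_{i=1}^N|T_{I_i}(f,g_i,w_i)|\lesssim LN^{1-c}.
\end{equation}
Moreover, for unit vectors $f_j\in\cH_{\lambda_j}$,
\begin{equation}\label{three}
|T_I(f_1,f_2,f_3)|\lesssim LR^{-1/2}.
\end{equation}
\end{prop}

We begin with a lemma in the time variable.

\begin{lem}\label{time}
Let $h\in L^2(\R)$ be Hilbert space valued, with Fourier support outside $(-d,d)$. There are weights $0\leq W_i\leq1$, depending only on $I_i$ and $d$, such that $\sum W_i^4\lesssim1$ and
$$\Big|\int_{I_i}\lr{h,w}\dd t\Big|\lesssim d^{-1/2}\|W_ih\|_{L^2}\|w\|_{V^2}.$$
Also $(\sum_i\|\int_{I_i}h\|^{4/3})^{3/4}\lesssim d^{-1/4}\|h\|_{L^{4/3}}$.
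\end{lem}

\begin{prf}
If $|I_i|\leq1/d$, take $W_i=1_{I_i}$ and use H\"older's inequality. Otherwise take $W_i=(1+d\,\mathrm{dist}(t,I_i))^{-1}$. We may replace $w_i=1_{I_i}w$ by $w_i-\varphi_d*w_i$, where $\varphi_d$ is a Schwartz approximate identity of width $1/d$ with Fourier support in $(-d,d)$. Since $\int\|w_i(t)-w_i(t-s)\|^2\dd t\leq|s|\|w_i\|_{V^2}^2$, this difference has $L^2$ norm $O(d^{-1/2}\|w\|_{V^2})$. It is also $O(W_i^2\|w\|_{V^2})$ pointwise, and the first claim follows. For the second, $|1_{I_i}-\varphi_d*1_{I_i}|\lesssim(1+d\,\mathrm{dist}(t,\partial I_i))^{-2}$. These functions have bounded sum and integrals $O(1/d)$, so H\"older's inequality applies again.
\end{prf}

A \emph{wave} is a function $u=\e^{-it\tau(\D)}f$ with $\tau(\xi)=\pm\lr{\xi}_M$ or $\pm\lr{\xi}_m$. We call $(\tau,\xi)$ its momentum and $v=\xi/\tau$ its velocity. Complex conjugation reverses the momentum and keeps the velocity. A \emph{spinor wave} has mass $M$ and satisfies $\hat f=\Pi\hat f$, where $\Pi=\frac12(1+H(\xi)/\tau)$. For a unit vector $e$ let $\Pi_e=\frac12(1+\alpha\cdot e)$. The anticommutation relations give
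\begin{equation}\label{alg}
\beta\Pi_e=\Pi_{-e}\beta,\qquad|\Pi\,\Pi_{-e}|^2=\tfrac12(1-e\cdot v),\qquad|\Pi\beta\Pi'|^2\leq2(1-v\cdot v'),
\end{equation}
the last because $\mathrm{tr}(\Pi\beta\Pi'\beta)=1-v\cdot v'+M^2/(\tau\tau')$.

\begin{lem}\label{known}
Let $u,u'$ be waves with data $f,f'$.\\
(a) If $\hat f$ is supported in $A_\lambda$ and in a cube of side $\ell\geq1$, then $\|u\|_{L^q_tL^r_x}\lesssim(\ell\lambda)^{1/q}\|f\|_2$ for $\frac1q+\frac1r=\frac12$, $q>2$.\\
(b) Suppose that $e\cdot(v-v')\geq\gamma>0$ on the supports, for some unit vector $e$, and that the projection of $\mathrm{supp}\,\hat f'$ along $e$ has area at most $a$. Then $\|uu'\|_{L^2_{t,x}}\lesssim(a/\gamma)^{1/2}\|f\|_2\|f'\|_2$.
\end{lem}

Part (a) is \cite[Lemma 3.1]{BH}, after \cite{KlT}. Part (b) is the usual Cauchy--Schwarz argument: the convex function $\eta\mapsto|\tau(\xi-\eta)|+|\tau'(\eta)|$ crosses each level at most twice on a line parallel to $e$, and its derivative has modulus at least $\gamma$ on the supports.

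Now we decompose $b_t$. For free solutions, $B$ is a finite sum of scalar and spinor \emph{terms}
$$G=\lr{\D}_m^{-1/2}\lr{\beta u_1,u_2}\qquad\hbox{and}\qquad G=(\lr{\D}_m^{-1/2}u_1)\beta u_2,$$
possibly with $1,2$ interchanged, where each $u_j$ is a scalar or spinor wave. We write $f,g$ for the data of the two factors, $(\tau_j,\xi_j)$ for their momenta, $M_j$ for their masses, and $(\tau,\xi)$ for the sum of the momenta. In a scalar term the second factor is $\bar u_2$. We split a spinor output by the two projections $\Pi$, so that the output has a dispersion relation $\tau_3(\xi)$, of mass $M_3$. The contribution to $b_t$ in $A_{\lambda_3}$ is then
\begin{equation}\label{h}
\hat h(t,\xi)=1_{A_{\lambda_3}}(\xi)\int_{\xi_1+\xi_2=\xi}\e^{-it\Omega}\,n\,\hat f(\xi_1)\hat g(\xi_2),\qquad\Omega=\tau-\tau_3(\xi).
\end{equation}
Up to a constant, $n=\lr{\xi_\phi}_m^{-1/2}\Pi\beta\Pi'$. Here $\xi_\phi\in A_{\lambda_\phi}$ is the scalar one of the three frequencies, and $\Pi,\Pi'$ belong to the other two.

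For dyadic $\theta\in[1/\lambda_*,1]$ we make a Whitney decomposition of the pairs of directions of $v_1,v_2$. It consists of pairs of caps of size $O(\theta)$ at distance $\sim\theta$, or $O(\theta)$ if $\theta=1/\lambda_*$. We further restrict $\xi_1,\xi_2$ to cubes of side $\lambda_3$ whose sum meets $A_{\lambda_3}$. This gives \emph{pieces} $(f_\kappa,g_\kappa)$ of scale $\theta$, with $\sum_\kappa\|f_\kappa\|_2^2\lesssim\|f\|_2^2$ and $\sum_\kappa\|g_\kappa\|_2^2\lesssim\|g\|_2^2$ for each $\theta$. Since $1-|v_j|\sim\lambda_j^{-2}$, each piece has an axis $e$ such that
\begin{equation}\label{piece}
|v_j-e|\lesssim\theta,\qquad|\tau_j-e\cdot\xi_j|\lesssim\lambda_j\theta^2,\qquad1-v_1\cdot v_2\sim\theta^2.
\end{equation}
By \eqref{alg}, a spinor wave of the piece can be written as
\begin{equation}\label{Lam}
u_j=\Lambda\tilde u_j,\qquad\Lambda=\Pi_e+\theta\Pi_{-e}.
\end{equation}
A tilde always denotes a wave whose Fourier data are pointwise bounded by a constant times the original ones.

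Set $\nu=\theta\sqrt{\lambda_1\lambda_2}\geq1$, $d_+=\lambda_3+\nu$ and $d_-=\nu^2/d_+$. We have
\begin{equation}\label{Gam}
\Gamma:=\tau^2-\tau_3(\xi)^2=M_1^2+M_2^2-M_3^2+2\tau_1\tau_2(1-v_1\cdot v_2).
\end{equation}
Hence $|\Gamma|\lesssim\nu^2$, with $|\Gamma|\sim\nu^2$ for large $\nu$, and $|\tau|+|\tau_3|\sim d_+$. Fix a large $C_0$, and call $\theta$ \emph{exceptional} if $\lambda\theta\leq C_0$ and $R\leq C_0$. For all other $\theta$,
\begin{equation}\label{nonres}
|\Gamma|\sim\nu^2,\qquad\hbox{so that }|\Omega|\sim d_-\hbox{ or }|\Omega|\sim d_+\hbox{ when }\xi\in A_{\lambda_3}.
\end{equation}
Indeed, if $\nu\lesssim1$ then $\lambda_1\sim\lambda_2\sim\lambda$ and $\lambda\theta\lesssim1$, so $R>C_0$. Then \eqref{piece} gives $\tau^2-|\xi|^2\lesssim\lambda_3/\lambda$, whence $\Gamma\leq-M_3^2/2$.

For each piece, let $E_-$ be the set of $\xi\in A_{\lambda_3}$ with $|\tau_3-e\cdot\xi|\leq C(d_-+\lambda\theta^2)$, where $C$ is large, and let $E_+=A_{\lambda_3}\setminus E_-$. On $E_+$ we have $|\Omega|\gg d_-$ and therefore $|\Omega|\sim d_+$, also for exceptional $\theta$. The \emph{resonant part} of $h$ is the contribution of the sets $E_-$ at the exceptional scales. The rest is the \emph{regular part}.

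The next lemma uses null variables like those of \cite{FW}. Call $\theta$ \emph{large} if $\theta\geq C_1/\lambda_*$, for a suitable $C_1>C_0$. All but $O(1)$ scales are large.

\begin{lem}\label{nullco}
For a piece, $\|u_1u_2\|_{L^2}\lesssim(\mu\lambda_*)^{1/2}\|f\|_2\|g\|_2$. If $\theta$ is large and $|\hat f|\leq1_E$, then also
$$\|u_1u_2\|_{L^2}\lesssim\lambda\Big(\frac{R^2|E|}{\lambda_1^3\theta^2}\Big)^{1/20}|E|^{1/2}\|g\|_2.$$
\end{lem}

\begin{prf}
We argue componentwise. After conjugating, splitting into $O(1)$ sectors and rotating, we may assume that $\tau_1,\tau_2>0$ and $|\xi^\parallel|\leq|\xi|/2$ on both supports, where $\xi=(\xi^\parallel,\xi^\perp)\in\R\times\R^2$. Use $k=\tau_j(\xi)+\xi^\parallel\sim\lambda_j$ and $\xi^\perp$ as variables. The Jacobian is $\sim1$, and $\tau_j-\xi^\parallel=(M_j^2+|\xi^\perp|^2)/k$. With $s=(x^\parallel+t)/2$ we get
$$u_1=\int\e^{ik(x^\parallel-t)/2-isM_1^2/k}U_k\,\dd k,\qquad
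U_k=\int\e^{i(x^\perp\cdot\xi^\perp-s|\xi^\perp|^2/k)}F_k(\xi^\perp)\dd\xi^\perp,$$
where $|F_k|\sim|\hat f|$. Write $u_2$ in the same way with $V_k,G_k$. Plancherel's theorem and Minkowski's inequality give
\begin{equation}\label{slice}
\|u_1u_2\|_{L^2}\lesssim\Big\|\int\|U_aV_{k-a}\|_{L^2_{s,x^\perp}}\dd a\Big\|_{L^2_k}.
\end{equation}
Write the frequencies of $U_a,V_b$ as $ay,bz$ with $y,z\in\C$. Let $(y,z)\mapsto(y_\varphi,z_\varphi)$ be the measure preserving map which fixes $ay+bz$ and multiplies $y-z$ by $\e^{i\varphi}$. By Plancherel's theorem again,
\begin{equation}\label{coll}
\|U_aV_b\|_2^2\lesssim\frac{ab}{a+b}\iint\!\int_0^{2\pi}|F_a(ay)G_b(bz)F_a(ay_\varphi)G_b(bz_\varphi)|\,\dd\varphi\,\dd(ay)\,\dd(bz).
\end{equation}
This is $O(\lambda_*\|F_a\|_2^2\|G_b\|_2^2)$. One of $a,b$ lies in an interval of length $O(\mu)$, so \eqref{slice} and the convolution inequality prove the first claim.

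Now let $\theta$ be large. We have $y=v^\perp/(1+v^\parallel)$, which is stereographic projection when $|v|=1$. So $|y-z|\sim\theta$ on the supports. Let $E_a=\{F_a\neq0\}$. By symmetry we may replace $|G_b(bz)G_b(bz_\varphi)|$ by $|G_b(bz)|^2$ in \eqref{coll}. Fix $z$ with $G_b(bz)\neq0$, and put $Y=a^{-1}E_a-z\subset\{|y|\sim\theta\}$. Then
$$y_\varphi-z=\gamma_\varphi(y-z),\qquad\gamma_\varphi=A+A'\e^{i\varphi},\qquad A=\frac a{a+b},\quad A'=\frac b{a+b}.$$
The map $(\varphi,\varphi')\mapsto\zeta=\gamma_{\varphi'}/\gamma_\varphi$ is at most two-to-one over $\zeta\neq0,1$, since two distinct circles meet at most twice. The modulus of its Jacobian is at least $AA'^2|j|\gtrsim R^{-2}|j|$, where
$$j=2\sin\tfrac{\varphi'-\varphi}2\,\big(A\cos\tfrac{\varphi'-\varphi}2+A'\cos\tfrac{\varphi'+\varphi}2\big).$$
As $A+A'=1$, the set $\{|j|\leq\epsilon\}$ has measure $O(\epsilon^{1/4})$. Put $\eta=R^2|Y|/\theta^2$. For $w\in Y$, the set of $(\varphi,\varphi')$ with $\zeta w\in Y$ thus has measure $O(\epsilon^{1/4}+\eta/\epsilon)=O(\eta^{1/5})$, on taking $\epsilon=\eta^{4/5}$. We apply Cauchy--Schwarz in $y$ and substitute $w=\gamma_\varphi y$, noting that $|\gamma_\varphi|\sim1$ when $y,w\in Y$. This yields
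$$\int_Y\int_0^{2\pi}1_Y(\gamma_\varphi y)\,\dd\varphi\,\dd y\lesssim\eta^{1/10}|Y|.$$
Hence $\|U_aV_b\|_2\lesssim\lambda_*^{1/2}(R/\lambda_1\theta)^{1/10}|E_a|^{11/20}\|G_b\|_2$. Insert this in \eqref{slice} and use $\int|E_a|^{11/20}\dd a\lesssim\lambda_1^{9/20}|E|^{11/20}$.
\end{prf}

We say that $f$ is an \emph{atom of size} $a$ if $|\hat f|\leq a^{-1/2}1_E$ with $|E|\leq a$. By \cite[Lemma 5.1]{KT}, for any $a>0$ we can write $f=\sum_{k\in\mathbb Z}c_kf_k$, where $f_k$ is an atom of size $4^ka$, $c_k\geq0$ and $\sum c_k^2\lesssim\|f\|_2^2$. Each $c_k\hat f_k$ is the restriction of $\hat f$ to a set.

A spinor term is \emph{bad} if $\lambda>C_0\lambda_3$ and $\tau_1\tau_2<0$. Put $K=1$ for bad terms and $K=R^{-1/2}$ for all others.

\begin{lem}\label{scale}
Let $h^\theta$ be the regular part at the scale $\theta=2^j$. Assume $\|f\|_2$, $\|g\|_2$, $\|w\|_{V^2}\leq1$, and put $X_i=|\int_{I_i}\lr{h^\theta,w}\dd t|$.\\
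(i) We have $X_i\lesssim K$.\\
(ii) If $\theta$ is large and $f,g$ are atoms of sizes $4^k\lambda_1^3$, $4^l\lambda_2^3$, then $X_i\lesssim K\mm^2$, where $\mm=\min(1,R^C2^{-(|k-j|+|l-j|)/40})$.\\
(iii) We have $X_i\lesssim K^{-2}a_i$, where $\sum a_i^4\lesssim1$ and the $a_i$ do not depend on $g$ or $w$. The same holds with $f$ and $g$ interchanged.
\end{lem}

\begin{prf}
We start with (iii). Fix a piece. By \eqref{alg},
$$|\Lambda\beta\Lambda|\lesssim\theta,\qquad|\Pi\beta\Lambda|^2\lesssim|\tau_3-e\cdot\xi|/\lambda_3+\theta^2,$$
where $\Pi$ is the output projection. Also $\lambda\theta^2/\lambda_3\lesssim d_-/\mu$ and $1\leq d_+/\mu$. So \eqref{Lam} shows that the part of $h(t)$ with frequencies in $E_\pm$ has norm
$$\lesssim(d_\pm/\mu\lambda_\phi)^{1/2}\|\tilde u_1(t)\|_{L^4}\|\tilde u_2(t)\|_{L^4}.$$
On this part $|\Omega|\gtrsim d_\pm$. Lemma \ref{time}, with $W_i$ the sum of the two weights, gives
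$$X_i\lesssim(\mu\lambda_\phi)^{-1/2}\sum_\kappa\|W_i\tilde u_{1,\kappa}\|_{L^4}\|\tilde u_{2,\kappa}\|_{L^4}.$$
Take $a_i=(\lambda_1\lambda_3)^{-1/4}(\sum_\kappa\|W_i\tilde u_{1,\kappa}\|_{L^4}^2)^{1/2}$. Lemma \ref{known}(a) and Minkowski's inequality give $\sum a_i^4\lesssim1$, and (iii) follows from $(\lambda_3/\mu\lambda_\phi)^{1/2}(\lambda_1\lambda_2)^{1/4}\lesssim K^{-2}$. This also proves (i) for exceptional $\theta$, where $K\sim1$.

Let $\theta$ be non-exceptional. By \eqref{nonres} and Lemma \ref{time}, $X_i$ is bounded by the $L^2_{t,x}$ norm of $|\partial_t|^{-1/2}h^\theta$. Apply the identity \eqref{Gam} to the two spinor momenta, with velocities $v,v'$, and use \eqref{alg}. Since $|\Omega|d_+\gtrsim1$, we obtain
\begin{equation}\label{symb}
|n|^2\lesssim\frac{1-v\cdot v'}{\lambda_\phi}\lesssim\frac{|\Omega|\,\ell}{\mu\lambda^2},
\end{equation}
with $\ell=d_+$ for scalar terms and $\ell=\lambda$ for spinor terms. Hence a piece contributes $O((\ell/\mu\lambda^2)^{1/2}\|u_1^\sharp u_2^\sharp\|_{L^2})$, where $u_1^\sharp,u_2^\sharp$ have the Fourier data $|\hat f_\kappa|,|\hat g_\kappa|$.

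This is $O(K\|f_\kappa\|_2\|g_\kappa\|_2)$. Indeed, if $\lambda\leq C_0\lambda_3$, use Lemma \ref{nullco} with $\lambda_*\sim\mu$. If $\lambda>C_0\lambda_3$ and $\tau_1\tau_2>0$, the velocities are nearly opposite unit vectors, and we use Lemma \ref{known}(b) with $a\sim\mu^2$. If $\lambda>C_0\lambda_3$ and $\tau_1\tau_2<0$, then $|\tau|\lesssim\lambda_3$, so $d_+\sim\mu$, and we use Lemma \ref{nullco} again. Summing over $\kappa$ proves (i).

For (ii), the output of a piece lies within $O(\lambda\theta)$ of its axis, and there are $O(R^3)$ pairs of cubes. So each $\xi\in A_{\lambda_3}$ belongs to $O(R^5)$ outputs, and
$$X_i^2\lesssim R^C\lambda^{-2}\sum_\kappa\|u_{1,\kappa}^\sharp u_{2,\kappa}^\sharp\|_{L^2}^2.$$
Each norm here is $O(R\lambda2^{-|k-j|/10}\|g_\kappa\|_2)$. For $k\leq j$ this is the second bound of Lemma \ref{nullco}. For $k\geq j$ it follows from the first, because $\|f_\kappa\|_2\lesssim2^{j-k}$. Now interchange $f$ and $g$, take the geometric mean, and combine with (i).
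\end{prf}

The angles are summed by means of the elementary inequality
\begin{equation}\label{schur}
\sum_{j,k,l}\mm\,c_kc'_l\lesssim L\|c\|_{\ell^2}\|c'\|_{\ell^2}.
\end{equation}

\begin{prf}[Proof of Proposition \ref{two}, regular part]
At the $O(1)$ scales which are not large, (i) and (iii) give $X_i\lesssim a_i^{1/4}$, and $\sum a_i^{1/4}\lesssim N^{15/16}$. At the large scales, decompose $f$ and $g_i$ into atoms with coefficients $c_k$ and $c_{i,l}$. For atoms, (i)--(iii) give $X_i\lesssim\mm a_i^{1/4}$, with $a_i$ depending on $j$ and $k$. We have
$$\sum_ic_{i,l}a_i^{1/4}\lesssim N^{7/16}\Big(\sum_ic_{i,l}^2\Big)^{1/2},$$
so \eqref{schur} bounds the total by $LN^{15/16}$. For \eqref{three} we may assume $\lambda_3=\lambda$, by symmetry. Then no term is bad, and (i), (ii) and \eqref{schur} give $LR^{-1/2}$.
\end{prf}

\section{Resonant Case}

In this section we finish the proof of Proposition \ref{two}. The required estimate is the following.

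\begin{prop}\label{res}
There is $p\in(1,2)$ such that the resonant part $h$ of every term satisfies
\begin{equation}\label{Vp}
\Big(\sum_i\Big\|\int_{I_i}h\,\dd t\Big\|_{L^2}^p\Big)^{1/p}\lesssim\|f\|_2\|g\|_2.
\end{equation}
\end{prop}

\begin{prf}[Proof of Proposition \ref{two}, resonant part]
Choose $q>2$ with $1/p+1/q>1$. By \eqref{Vp} and Young's inequality for Stieltjes integrals \cite{Yo},
\begin{equation}\label{young}
\Big|\int_I\lr{h,w}\dd t\Big|\lesssim\|f\|_2\|g\|_2\|w\|_{V^q}.
\end{equation}
As $R\sim1$, this contains \eqref{three}. For \eqref{div}, multiply the $w_i$ by unimodular constants so that all $N$ integrals are nonnegative. Apply \eqref{young} to $g=\sum\epsilon_ig_i$ and $w=\sum\epsilon_i1_{I_i}w_i$, with independent random signs $\epsilon_i$. The expectation of the integral is the sum to be estimated. Since $\mathbb E\|g\|_2\leq N^{1/2}$ and $\|w\|_{V^q}\lesssim N^{1/q}$, that sum is $O(N^{1/2+1/q})$.
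\end{prf}

By Cauchy--Schwarz, it is enough to prove \eqref{Vp} for one piece. We use $(\lambda(\tau-e\cdot\xi),\lambda^{-1}e\cdot\xi,\xi^\perp)$ as new momentum variables and $t/\lambda$ as new time, and keep the old names. With $L^2$ normalization, this preserves the form \eqref{h} and replaces $n$ by $\lambda^{3/2}n$. The Minkowski form becomes
$$Q=\lambda^{-2}\tau^2+2\tau\xi^\parallel-|\xi^\perp|^2.$$
The three momenta $p_j$ now lie in a bounded set. They satisfy $Q(p_j)=M_j^2$ and $|Q(p_j,e_0)|\sim1$, where $e_0=(1,0,0,0)$, and $p_1+p_2=p_3+\Omega e_0$. So the mass shells are locally graphs of functions $\omega_j$ with definite Hessians and bounded derivatives, uniformly in $\lambda$. The new symbol also has bounded derivatives, because $\lambda(\Pi-\Pi_e)$ has and $\Pi_e\beta\Pi_e=0$.

We restrict the frequencies of $f,g$ to small balls and drop the sharp cutoff on the output. A smooth symbol can be removed by a Fourier series. The $L^{8/3}_tL^4_x$ Strichartz estimate \cite{KT} then gives $\|h\|_{L^{4/3}_tL^2_x}\lesssim\|f\|_2\|g\|_2$. Thus Lemma \ref{time} proves \eqref{Vp} for pairs of balls on which $|\Omega|\gtrsim1$. Where $\Omega$ is small,
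$$|\Omega|\sim|2Q(p_1,p_2)+M_1^2+M_2^2-M_3^2|,\qquad|Q(p_1,p_2)|=M_1M_2\cosh r,$$
where $r$ is the hyperbolic distance between $p_1/m_1$ and $p_2/m_2$, with suitably signed masses $m_j=\pm M_j$. The number $|M_3^2-M_1^2-M_2^2|/(2M_1M_2)$ is less than, equal to or greater than $1$ according as $m/2M$ is. This leads to three cases.
\begin{itemize}
\item If $m<2M$, then $\Omega$ is never small, and we are done.

\item If $m=2M$, then $|\Omega|\sim\rho^2$, where $\rho=|\xi_1/m_1-\xi_2/m_2|$. At $\rho=0$ the two spinors have opposite momenta, so $\Pi\beta\Pi'=0$, because $\beta H(-\xi)=H(\xi)\beta$. Make a Whitney decomposition into pairs of cubes of side $\sim\rho$. On each pair $n/\rho$ is smooth at the scale $\rho$. The argument above and Cauchy--Schwarz give \eqref{Vp} with $p=4/3$ and the factor $\rho\cdot\rho^{-1/2}$, which is summable.

\item If $m>2M$, the remaining pairs of balls are close to an exact resonance $\bar p_1+\bar p_2=\bar p_3$, at which $r$ is a fixed positive number.
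\end{itemize}

In the last case, choose a $Q$-orthonormal basis $e_1,e_2,e_3$ of the complement of $\bar p_3$, with $e_1$ in the plane of the $\bar p_j$. For a small fixed $\epsilon$ write
$$p_j=\bar p_j+\epsilon^2\tau e_0+\epsilon^2\xi^\parallel e_1+\epsilon\,\xi^\perp\cdot(e_2,e_3).$$
This again preserves the form \eqref{h}. Expanding $Q(p_j)=M_j^2$, we find
\begin{equation}\label{model}
\omega_j(\xi)=\frac{b_j\xi^\parallel+|\xi^\perp|^2/2}{a_j}+O(\epsilon),\qquad a_1+a_2=a_3,\quad b_1=-b_2,\quad b_3=0.
\end{equation}
Here $a_j=Q(\bar p_j,e_0)$ and $b_j=-Q(\bar p_j,e_1)$, so that $|a_j|\sim|b_1|\sim1$. The error is $O(\epsilon)$ in any fixed $C^N$ norm on any fixed ball. In particular, the numbers $c_j=b_j/a_j$ are separated. Let $\xi,\eta$ now denote the frequencies of $f,g$, and write $\Omega(\xi,\eta)=\omega_1(\xi)+\omega_2(\eta)-\omega_3(\xi+\eta)$. At a resonance the conormals $Q(p_j,\cdot)$ are linearly dependent. Therefore
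\begin{equation}\label{line}
\nabla\omega_1(\xi),\ \nabla\omega_2(\eta),\ \nabla\omega_3(\xi+\eta)\hbox{ lie on a line whenever }\Omega=0.
\end{equation}
It remains to prove \eqref{Vp} under \eqref{model} and \eqref{line}, with $n=1$ and with scalar $\hat f,\hat g$ supported in the unit ball.

We need two known results. The first is the bilinear restriction theorem of Wolff and Tao for general phases, in the form of \cite[Theorem 1.1 and Lemma 2.1]{CH}. Suppose that two smooth phases on small balls in $\R^3$ have separated gradients, and that $|(\nabla\omega_j(\xi)-\nabla\omega_j(\xi'))\cdot(\xi-\xi')|\gtrsim|\xi-\xi'|^2$ whenever $\xi,\xi'$ lie on one level set of $\omega_j-\omega_k(\cdot-w)$, where $\{j,k\}=\{1,2\}$. Then $u_1=\e^{-it\omega_1(\D)}f$ and $u_2=\e^{-it\omega_2(\D)}g$ satisfy $\|u_1u_2\|_{L^r_{t,x}}\lesssim\|f\|_2\|g\|_2$ for $r>3/2$.

The hypotheses hold for \eqref{model}, since on these level sets $\xi^\parallel$ is a Lipschitz function of $\xi^\perp$. We take $r=8/5$. We also have a bound in $L^{3/2}_tL^3_x$, by the Strichartz estimate for the decay $|t|^{-1}$, and $\|u_1u_2\|_\infty\lesssim\|\hat f\|_1\|\hat g\|_1$. Interpolation with the weights $\frac{24}{35},\frac3{14},\frac1{10}$ gives, for Fourier supports in a fixed ball,
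\begin{equation}\label{bil}
\|u_1u_2\|_{L^{7/4}_tL^2_x}\lesssim\|\hat f\|_{20/11}\|\hat g\|_{20/11}.
\end{equation}
The second result concerns Radon transforms; see \cite[Chapter XI]{St} and \cite{Br}.

\begin{lem}\label{radon}
Let $\Phi(y,y')$ be smooth and real on $\R^n\times\R^n$, $n\geq2$. Let $a$ be a smooth cutoff on whose support the rotational curvature $\det\left(\begin{smallmatrix}0&\Phi_{y'}\\ \Phi_y&\Phi_{yy'}\end{smallmatrix}\right)$ is bounded away from zero. Then, uniformly in $x\in\R$:\\
(a) the kernel $a\,\delta(\Phi-x)$ is bounded from $L^{(n+1)/n}$ to $L^{n+1}$;\\
(b) for $\chi\in C_c^\infty(\R\setminus\{0\})$ and $\ell\geq1$, the kernel $a\int\chi(s/\ell)\e^{is(\Phi-x)}\dd s$ has norm $O(\ell^{-(n-1)/2})$ on $L^2$.
\end{lem}

The kernel in (b) decays rapidly for large $x$. By superposition, if $k$ has Fourier support in $|s|\sim\ell$, then
\begin{equation}\label{sup}
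\|a\,k(\Phi)\|_{L^2\to L^2}\lesssim\ell^{-1/2}\int|k(x)|(1+|x|)^{-2}\dd x.
\end{equation}
Note that $\Omega(\xi,\eta)$ has the rotational curvature $\pm c_1c_2/a_3^2+O(\epsilon)$.

We shall expand the square of $\|\int_Ih\|$. Put $\eta'=\xi+\eta-\xi'$, $\Omega'=\Omega(\xi',\eta')$, $y=\xi^\perp$, $y'=\xi'^\perp$ and $\Xi=\Omega^2+\Omega'^2+|y-y'|^4$. For an amplitude $a(\xi,\eta,\xi')$ and intervals $J,J'$, let
$$\cN(J,J')=\int_J\!\int_{J'}\!\int\e^{-it\Omega+it'\Omega'}a\,\hat f(\xi)\hat g(\eta)\overline{\hat f(\xi')\hat g(\eta')}\,\dd\xi\,\dd\eta\,\dd\xi'\,\dd t'\,\dd t.$$

\begin{lem}\label{cell}
Assume \eqref{model}, and let $a$ be a smooth cutoff supported where $\Xi\sim1$. Let $\hat f,\hat g$ be supported in subsets of a fixed ball, of measures $\delta_1,\delta_2$. Then for $56/57\leq s\leq1$,
$$\Big(\sum_i|\cN(I_i,I_i)|^s\Big)^{1/s}\lesssim(\delta_1\delta_2)^{1/80}\|f\|_2^2\|g\|_2^2.$$
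\end{lem}

\begin{prf}
Normalize $\|f\|_2=\|g\|_2=1$. Divide the $(t,t')$ plane into dyadic squares $J\times J'$: the unit squares touching the diagonal, and Whitney squares of side $\ell\geq1$ with $\mathrm{dist}(J,J')\sim\ell$. Let $N_{i,\ell}$ be the sum of $|\cN(I_i\cap J,I_i\cap J')|$ over the squares of side $\ell$. We claim that
\begin{equation}\label{twob}
\|N_{i,\ell}\|_{\ell_i^{7/8}}\lesssim\ell\,(\delta_1\delta_2)^{1/10},\qquad\sum_iN_{i,\ell}\lesssim\ell^{-1/3}.
\end{equation}
H\"older's inequality with the weights $1/8$ and $7/8$ then gives $\ell^{-1/6}(\delta_1\delta_2)^{1/80}$ in $\ell_i^{56/57}$, and we can sum over $\ell$.

For the first bound, expand $a$ in a Fourier series. This bounds $N_{i,\ell}$ by a rapidly convergent sum of expressions $\ell\,\|F\|_{L^{7/4}(I_i;L^2)}\|F'\|_{L^{7/4}(I_i;L^2)}$, where $F,F'$ are products of spatial translates of $u_1,u_2$. Now use \eqref{bil} and H\"older's inequality.

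For the second bound we may assume $\ell>1$. Then at most one $I_i$ meets both $J$ and $J'$. Put $w=\xi-\eta'=\xi'-\eta$ and $F_w(\xi)=\hat f(\xi)\overline{\hat g(\xi-w)}$. The product of the four functions is $F_w(\xi)\overline{F_w(\xi')}$, and $\int\|F_w\|_2^2\dd w\sim1$. So we fix $w$ and consider the kernels
$$a\,\overline{k_J(\Omega)}\,k_{J'}(\Omega'),\qquad k_J(x)=\int_{I_i\cap J}\e^{itx}\dd t,\qquad|k_J(x)|\leq\min(\ell,2/|x|),$$
in the variables $\xi,\xi'$. We must show that their sum, with arbitrary unimodular coefficients, has norm $O(\ell^{-1/3})$ on $L^2(\R^3)$. Since $c_1\neq c_2$, we may use $\cE=\omega_1(\xi)-\omega_2(\xi-w)$ and $y$ as coordinates, and likewise $\cE',y'$. Then $\Omega-\Omega'=\cE-\cE'$.

Consider one square. By a partition of unity and symmetry, we may assume that $|y-y'|\gtrsim1$ or $|\Omega|\gtrsim1$ on the support of $a$. A direct computation from \eqref{model} gives
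$$\Omega+\Omega'=\frac{|y-y'|^2}{a_3}+\frac{a_2-a_1}{a_3}(\cE+\cE')+C(w)+O(\epsilon).$$
So in the first case, for fixed $\cE,\cE'$, the function $\Omega'$ of $(y,y')$ has rotational curvature of size $\sim1$. Apply \eqref{sup} in two dimensions to $k(x)=\overline{k_J(x+\cE-\cE')}k_{J'}(x)$, whose Fourier support lies in $J'-J$. Schur's test in $\cE,\cE'$ gives the norm $O(\ell^{-1/2}\log^2\ell)$. In the second case we evaluate $k_J$. The kernel becomes a sum of two terms
$$\pm i\,\frac a\Omega\,\e^{-it_0(\cE-\cE')}\,\e^{-it_0\Omega'}k_{J'}(\Omega'),\qquad t_0\in\overline J.$$
The factor $\e^{-it_0(\cE-\cE')}$ does not affect the norm, and \eqref{sup} in three dimensions gives $O(\ell^{-1/2}\log\ell)$.

Finally, the squares are almost orthogonal. The phase is $-t(\cE-\cE')+(t'-t)\Omega'$, with $|t'-t|\lesssim\ell$. Conjugate by the Fourier transform in $\cE$, choosing its sign so that the dual variables are compared with $t$. Let $r$ be the larger of the distances of the two dual variables from $J$. Integration by parts shows that the kernel is $O(\ell^2r^{-20})$ when $r\geq C\ell$. By Schur's test, the sum of all these tails has norm $O(\ell^{-1})$. The remaining parts are supported in intervals of bounded overlap in each dual variable. This proves \eqref{twob}.
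\end{prf}

\begin{prf}[Proof of Proposition \ref{res}, case $m>2M$]
Up to a constant, $\|\int_Ih\|^2$ is $\cN(I,I)$ with $a=1$. Insert a smooth dyadic partition into the regions $\Xi\sim\rho^4$, $\rho\lesssim1$, and fix $\rho$.

Let $(\bar\xi,\bar\eta)$ be a resonant pair. By \eqref{line}, both $\nabla_\xi\Omega$ and $\nabla_\eta\Omega$ are parallel there to one vector $(1,\varsigma)$, which is a Lipschitz function of the pair. Put
$$\mathbf L\zeta=(\rho^2\zeta^\parallel-\rho\,\varsigma\cdot\zeta^\perp,\ \rho\zeta^\perp),$$
and call $\{(\bar\xi+\mathbf L\zeta,\bar\eta+\mathbf L\zeta'):|\zeta|,|\zeta'|\leq1\}$ a cell. On a fixed dilate of a cell, $|\Omega|\lesssim\rho^2$. Conversely, a point with $|\Omega|\lesssim\rho^2$ is moved to a resonant pair by changing $\xi^\parallel$ by $O(\rho^2)$. If the dilates of two cells meet, their vectors $\varsigma$ differ by $O(\rho)$, so the cells are comparable. Hence a maximal disjoint family of cells has dilates which cover $\{|\Omega|\lesssim\rho^2\}$ with bounded overlap. We insert an adapted partition of unity in $(\xi,\eta)$. The pair $(\xi',\eta')$ then lies in a dilate of the same cell, because $|y-y'|\lesssim\rho$, $|\Omega'|\lesssim\rho^2$ and $c_1\neq c_2$.

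On each cell, change variables by $\mathbf L$ and multiply the time by $\rho^2$. With $\bar\xi_1=\bar\xi$, $\bar\xi_2=\bar\eta$ and $\bar\xi_3=\bar\xi+\bar\eta$, the new phases are
$$\rho^{-2}\big(\omega_j(\bar\xi_j+\mathbf L\zeta)-\omega_j(\bar\xi_j)-\nabla\omega_3(\bar\xi_3)\cdot\mathbf L\zeta\big).$$
By Taylor's formula they again satisfy \eqref{model}. Since $\det\mathbf L=\rho^4$, the form $\cN$ is unchanged under $L^2$ normalization. Thus Lemma \ref{cell} applies.

Let $f,g$ be atoms of sizes $x_1\rho^4$, $x_2\rho^4$, with Fourier supports $E,F$. Let $\delta_1\rho^4,\delta_2\rho^4$ be the measures of the parts of $E,F$ in the two factors of a dilated cell. Then $\delta_j\lesssim\min(1,x_j)$. By Lemma \ref{radon}(a),
$$\sum_{\rm cells}\delta_1\delta_2\lesssim\rho^{-8}\big|\{(\xi,\eta)\in E\times F:|\Omega|\lesssim\rho^2\}\big|\lesssim\min\big(x_1x_2,(x_1x_2)^{3/4}\big).$$
Take $s=0.999$. By Lemma \ref{cell}, the scale $\rho$ contributes to $\sum_i\|\int_{I_i}h\|^{2s}$ at most a constant times
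\begin{align*}
\sum_{\rm cells}\Big(\frac{(\delta_1\delta_2)^{81/80}}{x_1x_2}\Big)^s
&\lesssim\frac{\min(x_1x_2,(x_1x_2)^{3/4})}{(x_1x_2)^s}\big(\min(1,x_1)\min(1,x_2)\big)^{1/100}\\
&\lesssim\exp\big(-(|\log x_1|+|\log x_2|)/200\big).
\end{align*}
The ratio $x_1/x_2$ does not depend on $\rho$, and the sum over $\rho$ is $O(\e^{-|\log(x_1/x_2)|/400})$. The decomposition into atoms and Schur's test now give \eqref{Vp} with $p=2s$.
\end{prf}

\section{Improvement for Four Waves}

Lemma \ref{scale} gains no power of $R$ for a bad term. In this section we recover the gain when the third function is itself produced by two free waves. The two signs of the output must be kept together here. Primes refer to the second pair of waves.

\begin{prop}\label{four}
There is $\delta\in(0,1/4)$ such that, for unit vectors $f,g,f',g'$ of frequencies $\lambda_1,\lambda_2,\lambda_1',\lambda_2'$,
$$|T_I(f,g,P_{\lambda_3}\cD(f',g'))|\lesssim(RR')^{-\delta}.$$
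\end{prop}

\begin{prf}
Fix a term and a scale for each pair. Let $h,h'$ be their contributions, including both output signs and the resonant parts, and put
$$\cQ=\int_I\Big\langle h(t),P_{\lambda_3}\int_0^th'(s)\dd s\Big\rangle\dd t.$$
A bound against $V^2$ functions implies a $V^2$ bound for the primitive, as we see by testing with $\sum1_{I_i}w_i$, where $\sum\|w_i\|^2=1$. So Lemma \ref{scale} and \eqref{young} give $|\cQ|\lesssim KK'$, with the further factors $\mm^2,\mm'^2$ for atoms at large scales. If neither term is bad, we conclude by \eqref{schur}.

Otherwise both are spinor terms. Put $J=R^{-1/6}$ for a bad term and $J=R^C$ for any other. It suffices to prove
\begin{equation}\label{JJ}
|\cQ|\lesssim JJ'.
\end{equation}
Indeed, a geometric mean giving small weight to \eqref{JJ} is then $O((RR')^{-2\delta}\mm\mm')$, where $\mm$ or $\mm'$ is omitted at scales which are not large, and \eqref{schur} applies. By Cauchy--Schwarz, we may prove \eqref{JJ} for one piece $G,G'$ of each term.

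First, $\|\int_Ih\|\lesssim J$ for every $I$. This is already known unless the term is bad. In that case $d_-\sim\nu^2/\mu$, the support of $\hat f$ has measure $O(\mu\nu^2)$, and \eqref{symb} gives $|n/\Omega|\lesssim(\mu\lambda d_-)^{-1/2}$. Integrating \eqref{h} in time and using the convolution inequality, we get $\|\int_Ih\|\lesssim R^{-1/2}$.

Hence an integration by parts interchanges the two pairs, with an error $O(JJ')$. Bad terms have no exceptional scales. So we may assume that $\theta'$ is not exceptional, and that either $\theta\leq\theta'$, or $\theta$ is exceptional and $G'$ is bad. By \eqref{nonres} we can define
$$\chi=\Gamma^{-1}P_{\lambda_3}(i\partial_t+H)G'\in L^2_{t,x},$$
where $\Gamma^{-1}$ is a space-time multiplier. Then $iP_{\lambda_3}\int_0^th'=\chi(0)-\e^{itH}\chi(t)$. Since $\chi\in L^2_{t,x}$, it follows that $\|\chi(0)\|_2\lesssim J'$. It remains to estimate $\iint|\lr{G,\chi}|\dd x\dd t$.

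Write $G'=\phi\beta\psi$, where $\phi=\lr{\D}_m^{-1/2}u_1'$ and $\psi=\Lambda'\tilde u_2'$. The Dirac equation for $\psi$ gives
$$(i\partial_t+H)G'=\big((i\partial_t-i\alpha\cdot\nabla)\phi\big)\beta\psi+2M\phi\psi.$$
For a momentum $(\tau,\xi)$ of $\phi$ put $\tau_\pm=\tau\pm e'\cdot\xi$, and let $\perp$ refer to $e'$. Then
$$(\tau+\alpha\cdot\xi)\beta\Lambda'=\Lambda'\big(\theta'\tau_+\Pi_{e'}+\theta'^{-1}\tau_-\Pi_{-e'}+\alpha\cdot\xi^\perp\big)\beta.$$
The bracket is $O(\lambda'\theta')$ by \eqref{piece}, and so is $M$. Thus
$$(i\partial_t+H)G'=\lambda'\theta'\,\lambda_1'^{-1/2}\Lambda'\,\tilde u_1'\tilde u_2',$$
with a matrix valued wave $\tilde u_1'$.

On the Fourier support of $G'$, the variables $\tau_+/\lambda'$, $\tau_-/(\lambda'\theta'^2)$ and $\xi^\perp/(\lambda'\theta')$ are bounded. In these variables $\Gamma/(\lambda'\theta')^2$ is a polynomial with bounded coefficients, of modulus $\gtrsim\lambda_1'\lambda_2'/\lambda'^2$ on that support. So $\Gamma^{-1}$ acts as a convolution whose kernel has $L^1$ norm $O(\varkappa(\lambda'\theta')^{-2})$, where $\varkappa=1$ if $G'$ is bad and $\varkappa=R'^C$ otherwise.

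Put $\gamma=|e-e'|$ and $\bar\theta=\max(\theta,\theta')$. Then $|\Lambda'\beta\Lambda|\lesssim\gamma+\bar\theta$ by \eqref{alg}. Therefore
$$\iint|\lr{G,\chi}|\lesssim\frac{\varkappa(\gamma+\bar\theta)}{\lambda'\theta'\sqrt{\lambda_1\lambda_1'}}\,\sup\iint|\tilde u_1||\tilde u_2||\tilde u_1'||\tilde u_2'|,$$
where the supremum is over space-time translates of the primed waves.

If $\gamma\gg\bar\theta$, apply Lemma \ref{known}(b) to $\tilde u_1\tilde u_1'$ and $\tilde u_2\tilde u_2'$, in the direction of $e-e'$ and with $a\lesssim\lambda_3\lambda'\theta'$. The right side is then $O(\varkappa\lambda_3/\sqrt{\lambda_1\lambda_1'})=O(JJ')$. If $\gamma\lesssim\bar\theta$, Lemma \ref{known}(a) bounds it by a constant times
$$\varkappa\,\frac{\bar\theta}{\theta'}\cdot\frac{\lambda_3(\lambda_1\lambda_2)^{1/q}(\lambda_1'\lambda_2')^{1/\tilde q}}{\lambda'\sqrt{\lambda_1\lambda_1'}},\qquad\{q,\tilde q\}=\{3,6\}.$$
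When $\theta\leq\theta'$, take $q=6$. A bad first pair then contributes $R^{-1/6}$, and a bad second pair $R'^{-5/6}$. When $\theta$ is exceptional and $G'$ is bad, we have $\bar\theta/\theta'\lesssim R'$, and $q=3$ gives $R'^{-1/6}$. This proves \eqref{JJ}.
\end{prf}

\section{Iteration Space $S$}

In this section we pass from free waves to general functions, and prove Theorems \ref{main} and \ref{large}. Let $\vartheta=c/(1+c)$ and $\sigma=\delta\vartheta/2$, with $c,\delta$ from Propositions \ref{two} and \ref{four}. For $w:\R\to\cH_{\lambda_3}$ define
$$\|w\|_Z=\sup_t\|w(t)\|+\sup R^\sigma|T_I(f,g,w)|,\qquad[w]=\|w\|_{V^2}^{1-\vartheta}\|w\|_Z^\vartheta.$$
The second supremum is over all $I,\lambda_1,\lambda_2$ and all unit vectors $f\in\cH_{\lambda_1}$, $g\in\cH_{\lambda_2}$. Clearly $\sup_t\|w(t)\|\leq[w]$. For constant functions, $\|w\|_Z+[w]\lesssim\|w\|$ by \eqref{three}.

\begin{lem}\label{sew}
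For $u_j:\R\to\cH_{\lambda_j}$ we have
\begin{align}
|T_I(u_1,u_2,u_3)|&\lesssim LR^{-\sigma\vartheta}[u_1][u_2][u_3],\label{t1}\\
|T_I(u_1,u_2,u_3)|&\lesssim L[u_1][u_2]\|u_3\|_{V^2}.\label{t2}
\end{align}
\end{lem}

\begin{prf}
Normalize $\|u_j\|_{V^2}=1$ and write $T=T_I$. Let $F(t)\in[0,3]$ be the sum of the squared $2$-variations of the $u_j$ on $(-\infty,t]$. The sets $\{t\in I:k\leq4^nF(t)<k+1\}$ form nested partitions $\mathcal P_n$ of $I$ into $O(4^n)$ intervals, possibly points. On each of them the $2$-variation of $u_j$ is at most $2^{-n}$. Let $u_j^n$ be a step function which takes one value of $u_j$ on each such interval, and set
$$S_n=T(u_1,u_2^n,u_3^n)+T(u_1^n,u_2,u_3^n)+T(u_1^n,u_2^n,u_3)-2T(u_1^n,u_2^n,u_3^n).$$
Then $S_n\to T(u_1,u_2,u_3)$, by uniform convergence.

Expand $S_{n+1}-S_n$ in the functions $u_j^n$, $\Delta_j=u_j^{n+1}-u_j^n$ and $r_j=u_j-u_j^{n+1}$. All terms with two or three factors $u_j^n$ cancel. Up to the order of the arguments, each remaining term is $T(x,\Delta,y)$, where $x$ is some $u_j^n$ or $\Delta_j$, and $y$ is some $\Delta_j$ or $r_j$. On each interval of $\mathcal P_{n+1}$, the function $\Delta$ is a constant of norm $O(2^{-n})$, and $y$ has $V^2$ norm $O(2^{-n})$. By telescoping, $x=\sum_{l\leq n+1}x_l$, where $x_l$ is a constant of norm $O(2^{-l})$ on each $J\in\mathcal P_l$. Apply \eqref{div} to the $N_J$ intervals of $\mathcal P_{n+1}$ inside $J$. By H\"older's inequality,
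$$|S_{n+1}-S_n|\lesssim L4^{-n}\sum_l2^{-l}\sum_{J\in\mathcal P_l}N_J^{1-c}\lesssim L4^{-cn}\sum_l2^{-(1-2c)l}\lesssim L4^{-cn}.$$
Hence $|T(u_1,u_2,u_3)-S_n|\lesssim L4^{-cn}$. Also $|S_0|\lesssim L$ by \eqref{div}.

Estimating $S_n$ on each interval separately gives $|S_n|\lesssim L4^nX$, both for $X=R^{-\sigma}\prod\|u_j\|_Z$ and for $X=\|u_1\|_Z\|u_2\|_Z$. Here we use the definition of $Z$, and in the second case also \eqref{div} with $N=1$. If $X<1$, choose $4^n\sim X^{-1/(1+c)}$. Otherwise take $n=0$. In both cases we obtain the bound $LX^\vartheta$.
\end{prf}

\begin{prop}\label{duh}
If $u,v$ take values in $\cH_{\lambda_1},\cH_{\lambda_2}$, then $w=P_{\lambda_3}\cD(u,v)$ satisfies $[w]\lesssim LR^{-\sigma\vartheta^2}[u][v]$.
\end{prop}

\begin{prf}
Let $[u]=[v]=1$. By duality, \eqref{t2} gives $\|w\|_{V^2}\lesssim L$, and \eqref{t1} gives $\sup_t\|w(t)\|\lesssim LR^{-\sigma\vartheta}$.

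Let $f',g'$ be unit vectors as in the definition of $Z$, and put $\zeta=P_{\lambda_3}\cD(f',g')$. Propositions \ref{two} and \ref{four} give $\|\zeta\|_{V^2}\lesssim L'$ and $\|\zeta\|_Z\lesssim R'^{-\delta}$. So $[\zeta]\lesssim R'^{-\sigma}$. For $I=[t_0,t_1]$, Fubini's theorem yields
$$T_I(f',g',w)=T_I(f',g',w(t_0))+T_I(u,v,\zeta)-T_I(u,v,\zeta(t_1)).$$
By \eqref{three} and \eqref{t1}, each term is $O(LR^{-\sigma\vartheta}R'^{-\sigma})$. Hence $\|w\|_Z\lesssim LR^{-\sigma\vartheta}$, and the claim follows.
\end{prf}

Let $S$ be the space of sums $u=\sum_{\lambda,n}w_{\lambda,n}$ of continuous functions $w_{\lambda,n}:\R\to\cH_\lambda$, with the norm
$$\|u\|_S=\inf\Big(\sum_\lambda\Big(\sum_n[w_{\lambda,n}]\Big)^2\Big)^{1/2}.$$
These series converge uniformly in $\cH$, and $V^2$ functions have limits at $\pm\infty$. So $S$ is a Banach space of bounded continuous functions with limits at $\pm\infty$. It contains the constants, with $\|f\|_S\lesssim\|f\|$. The two largest of three interacting frequencies are comparable. Thus Proposition \ref{duh} and Schur's test give
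\begin{equation}\label{final}
\|\cD(u,v)\|_S\lesssim\|u\|_S\|v\|_S.
\end{equation}
Here $\cD(u,v)$ agrees with the sum of its pieces because $B$ is bounded into $H^{-2}$.

\begin{prf}[Proof of Theorem \ref{main}]
For $u=\e^{it\cL}U$, the system is $u=U_0+\cD(u,u)$. By \eqref{final}, this is a contraction on a ball of radius $C\varepsilon$ in $S$, and the fixed point is Lipschitz in $U_0$. The limits $f_\pm=u(\pm\infty)$ exist since $u\in S$. The maps $U_0\mapsto f_\pm-U_0$ vanish at $0$ and have Lipschitz constant $O(\varepsilon)$, which gives the last assertion.

If we insert the weight $\lambda^2$ in the norm of $S$, then \eqref{final} holds with this weight placed on one factor at a time, because $\lambda_3\lesssim\max(\lambda_1,\lambda_2)$. So for $U_0\in H^2$ the Picard iterates, and hence $U$, are bounded in $L^\infty_tH^2$. Such solutions are unique by Gronwall's inequality.
\end{prf}

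\begin{prf}[Proof of Theorem \ref{large}]
For a closed, possibly unbounded interval $I$, define $\cD^I$ like $\cD$, with the factor $1_I(s)$ in the integral. Freezing a function outside $I$ increases $[\,\cdot\,]$ by at most a constant factor, so \eqref{final} holds for $\cD^I$, uniformly in $I$. Moreover, $\|\int_0^tF\|_S\lesssim\|F\|_{L^1_t\cH}$, by \eqref{three}, Fubini's theorem and Minkowski's inequality.

Any $f\in\cH$ is the sum of a small vector and a vector $f_1$ with $\hat f_1\in C_c^\infty$. By the dispersive estimate, $b_t(f_1,\cdot)$ has norm $O((1+|t|)^{-3/2})$ on $\cH$. Hence for any $\eta>0$ we can divide $\R$ into finitely many intervals $I$, on each of which $\cD^I(f,\cdot)$ has norm at most $\eta$ on $S$.

For (I), take $f=f_+$ and let $I=[t_0,\infty)$ be the last interval. If $\eta$ is small, the equation
$$v=\cD^I(f+v,f+v)-\cD^I(f+v,f+v)(+\infty)$$
is a contraction on a ball of radius $C\eta\|f\|$ in $S$. Then $\e^{-it\cL}(f+v)$ is the required solution on $I$.

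For (II), take $f=(z_0,0)$, so that $\cD(f,f)=0$. We must solve
$$v-2\cD(f,v)=(0,\psi_0)+\cD(v,v).$$
Choose $\eta=1/4$, make $0$ a division point, and order the intervals by their distance from $0$. Then $\cD^I(f,\cD^{I'}(f,\cdot))=0$ whenever $I$ precedes $I'$. So $1-2\cD(f,\cdot)$ is the ordered product of the invertible operators $1-2\cD^I(f,\cdot)$. For small $\psi_0$, the contraction principle gives a solution $v\in S$, and $\e^{-it\cL}(f+v)$ scatters in both directions.
\end{prf}

\end{document}
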